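\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prp}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[subsection]{Remark}

\def\LL{\mathcal{L}}
\def\CC{\mathcal{C}}
\def\DD{\mathcal{D}}
\def\EE{\mathcal{E}}
\def\PP{\mathcal{P}}
\def\XX{\mathcal{X}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\FF{\mathbb{F}}
\def\Fb{\overline{\mathbb{F}}}
\def\op{\mathrm{op}}
\def\Map{\mathrm{Map}}
\def\map{\mathrm{map}}
\def\Hom{\mathrm{Hom}}
\def\Sym{\mathrm{Sym}}
\def\Tot{\mathrm{Tot}}
\def\Fin{\mathrm{Fin}}
\def\Env{\mathrm{Env}}
\def\Ass{\mathrm{Ass}}
\def\CAlg{\mathrm{CAlg}}
\def\Mod{\mathrm{Mod}}
\def\eps{\varepsilon}

\begin{document}

\title{The lattice path operad and integral homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}

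\begin{abstract}
The integral chains of a simplicial set form a coalgebra over the lattice path operad of Batanin and Berger. We prove that this coalgebra, taken up to cobar equivalence, determines the homotopy type of every connected space, with no condition on the fundamental group and no finiteness assumption. This settles a conjecture of Rivera, Wierstra and Zeinalian on simplicial coalgebras. Their companion conjecture on $E_\infty$-coalgebras turns out to depend on the operad: it holds for lattice paths, and it fails for a cofibrant $E_\infty$-operad.
\end{abstract}

\maketitle

\section*{Introduction}

The natural operations on the cochains of a space assemble into an action of an $E_\infty$-operad \cite{BF,MS}. Batanin and Berger \cite{BB} derive this action from a coloured operad in sets, the \emph{lattice path operad} $\LL$, which coacts on the simplicial abelian group $\ZZ[X]$ of any simplicial set $X$. The interest of these operations lies in what they remember of $X$. Mandell \cite{Ma2} proved that integral $E_\infty$-cochains determine the homotopy type of a \emph{nilpotent space of finite type}. There are fully faithful integral models for such spaces \cite{Ho} and for simply connected finite complexes \cite{Yu}. At a single prime, Bachmann and Burklund \cite{BaB} removed the finite type hypothesis from Mandell's $p$-adic theorem \cite{Ma1} by passing to coalgebras.

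A quasi-isomorphism class cannot distinguish an acyclic space from a point, so general spaces call for a finer equivalence relation. A \emph{cobar equivalence} is a map of coalgebras which induces a quasi-isomorphism of cobar constructions. Rivera and Zeinalian \cite{RZ1,RZ2} showed that this relation retains the fundamental group. Over a field, the simplicial cocommutative coalgebra of chains then determines a space up to localization of its universal cover \cite{RWZ,RR}; integral simplicial coalgebras are also studied in \cite{St}. Rivera, Wierstra and Zeinalian \cite{RWZ} conjectured that the integral chains, up to cobar equivalence, determine \emph{every} connected homotopy type. They did so in two forms, one for simplicial cocommutative coalgebras and one for $E_\infty$-coalgebras.

The main result of this article, Theorem \ref{main}, is the following.
\begin{quote}
\emph{Two reduced Kan complexes $X$ and $Y$ are homotopy equivalent if and only if $\ZZ[X]$ and $\ZZ[Y]$ are connected by a zigzag of cobar equivalences of flat reduced $\LL$-coalgebras.}
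\end{quote}
Simplicial cocommutative coalgebras are special $\LL$-coalgebras, so the first form of the conjecture follows. The theorem is also the second form, with $E_\infty$-structures modelled by lattice paths. The choice of model matters: for a cofibrant $E_\infty$-operad we give a counterexample (Theorem \ref{counter}). The proof of the main theorem has four steps:
\begin{itemize}
\item[(i)] the realization of an $\LL$-coalgebra is an $E_\infty$-coalgebra;
\item[(ii)] an $\LL$-coalgebra which is cobar equivalent to $\ZZ[X]$ has a fundamental group and a \emph{universal cover}, and the latter is again an $\LL$-coalgebra;
\item[(iii)] a nilpotent space $Y$ is a retract of the space of group-like points of $\ZZ[Y]$, by a retraction which is natural up to coherent homotopy;
\item[(iv)] by this naturality, the retraction commutes with deck transformations.
\end{itemize}

The sections are arranged as follows.

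In Section \ref{coalg} we recall lattice paths and cobar equivalences, and carry out (i). This is a dual, $\infty$-categorical form of the condensation of \cite{BB}.

In Section \ref{cover} we construct the universal cover. The construction extends the one given in \cite{RWZ} for cocommutative coalgebras. In place of cocommutativity we use a calculus of auxiliary letters inserted into integer-strings.

In Section \ref{points} we prove (iii). The plan is Mandell's \cite{Ma2}: one forms an arithmetic square and eliminates a free loop space from its $p$-adic corner. His retraction is defined in the homotopy category of finite type spaces. This does not suffice here, since we need group actions, and since the universal cover of a finite complex is seldom of finite type. The $p$-adic input consists of two theorems, due to Bachmann--Burklund \cite{BaB} and Riedel \cite{Ri}, which are stated in (\ref{input}).

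In Section \ref{invariants} we prove the main theorem. We also show that the integral Hopf algebra of the loop space is a complete invariant of connected spaces, and we construct the counterexample.\vspace{1ex}

Two questions remain open. Our methods do not decide the conjecture for arbitrary coalgebras over the surjection operad, cf.\ Remark \ref{between}. We also do not characterize the $\LL$-coalgebras which come from spaces.\vspace{1ex}

Complexes are graded homologically. For $\infty$-categories we follow \cite{HA}. A \emph{coalgebra} in a symmetric monoidal $\infty$-category always means an $E_\infty$-coalgebra.

\section{Lattice path coalgebras}\label{coalg}

\subsection{Integer-strings}\label{strings}
We use the description of $\LL$ given in \cite[2.2]{BB}. The colours are the natural numbers. An element $w\in\LL(n_1,\dots,n_k;n)$ is a string made of $n$ bars and of the letters $1,\dots,k$, in which the letter $i$ occurs $n_i+1$ times. A string $v$ with $n_i$ bars consists of $n_i+1$ possibly empty segments. The composite $w\circ_iv$ is obtained by replacing the successive occurrences of $i$ in $w$ by these segments, and renaming the letters. The unary operations form the simplex category $\Delta$.

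\subsection{Coalgebras}\label{Lcoalg}
An \emph{$\LL$-coalgebra} in abelian groups is a sequence $C=(C_n)_{n\geq0}$ with maps
$$w:C_n\to C_{n_1}\otimes\cdots\otimes C_{n_k},\qquad w\in\LL(n_1,\dots,n_k;n),$$
compatible with units, permutations and substitution. In particular $C$ is a simplicial abelian group, and the strings without letters give counits $\eps:C_n\to\ZZ$. Applying $\eps$ to a tensor factor deletes the corresponding letter.

A simplicial set $X$ is an $\LL$-coalgebra in sets, and hence $\ZZ[X]$ is one in abelian groups \cite[2.20]{BB}. An occurrence of a letter which is preceded by $r$ bars selects the $r$-th vertex of a simplex, and each letter selects the possibly degenerate face spanned by its occurrences. The same rule, applied after the iterated coproduct, turns every simplicial cocommutative coalgebra into an $\LL$-coalgebra.

We call $C$ \emph{flat} if all $C_n$ are torsion-free. We call $C$ \emph{reduced} if there is a map of $\LL$-coalgebras $\ZZ[*]\to C$ which is bijective in degree $0$. Such a map is unique.

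\begin{lem}\label{contr}
For all $k,n\geq0$, the $k$-simplicial set $\LL(-,\dots,-;n)$ has contractible realization.
\end{lem}

\begin{proof}
For $k=0$ it is a point. For $k>0$, deleting the letter $1$ defines a map $\LL(-,n_2,\dots,n_k;n)\to\LL(n_2,\dots,n_k;n)$, natural in the remaining variables. A string with $N$ symbols has $N+1$ gaps, so the fibre over it is the simplex $\Delta[N]$. The claim follows by induction on $k$.
\end{proof}

\begin{prp}\label{realization}
Let $\CC$ be a presentably symmetric monoidal $\infty$-category. Geometric realization lifts to a functor from $\LL$-coalgebras in $\CC$ to coalgebras in $\CC$. This lift commutes with colimit-preserving symmetric monoidal functors.
\end{prp}

\begin{proof}
Let $\Env$ be the symmetric monoidal envelope of $\LL$. Its objects are finite families $(n_t)_{t\in T}$ of colours. A morphism $(m_s)_{s\in S}\to(n_t)_{t\in T}$ is a map $\phi:S\to T$ together with strings $w_t\in\LL((m_s)_{\phi(s)=t};n_t)$. An $\LL$-coalgebra is a symmetric monoidal functor $C:\Env^\op\to\CC$, and a coalgebra is a symmetric monoidal functor $\Fin^\op\to\CC$, where $\Fin$ is the category of finite sets.

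Left Kan extension along $q:\Env^\op\to\Fin^\op$ is symmetric monoidal for Day convolution. Therefore $q_!C$ is lax symmetric monoidal \cite{Gl}. Its value at $S$ is a colimit over the pairs $((n_t)_{t\in T},\,\phi:S\to T)$. The pairs with $\phi=\mathrm{id}_S$ form a copy of $(\Delta^\op)^S$, and this copy is cofinal. Indeed, the comma category under a given pair is the category of elements of $\prod_t\LL((-)_{\phi(s)=t};n_t)$, which is weakly contractible by Lemma \ref{contr}. Hence $(q_!C)(S)\simeq|C|^{\otimes S}$, and the lax structure maps are equivalences. The last assertion holds because such functors commute with left Kan extension.
\end{proof}

A flat $\LL$-coalgebra $C$ is an $\LL$-coalgebra in the derived $\infty$-category of $\ZZ$, so it has a realization $|C|$. A space has a unique coalgebra structure. The proposition therefore identifies $|\ZZ[X]|$, naturally in $X$, with the chains of the space $|X|$ equipped with the diagonal. We write $\ZZ[Y]$ for this coalgebra when $Y$ is a space.

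\subsection{Cobar equivalences}\label{cobar}
Let $C$ be flat and reduced. The strings $1|\cdots|1|12|2|\cdots|2$ make the normalized chain complex $NC$ a connected dg coalgebra; for $C=\ZZ[X]$ they give the Alexander--Whitney coproduct. Let $\Omega C$ be the cobar construction of $NC$. A map $C\to D$ is a \emph{cobar equivalence} if $\Omega C\to\Omega D$ is a quasi-isomorphism.

We use the following extension of Adams' theorem \cite{RZ1}: \emph{for a reduced Kan complex $X$, the augmented dg algebra $\Omega\ZZ[X]$ is naturally weakly equivalent to the chains on the loop space of $|X|$.} In particular, homotopy equivalences of reduced Kan complexes induce cobar equivalences.

\section{The universal cover of a lattice path coalgebra}\label{cover}

Throughout this section, $C$ is a flat reduced $\LL$-coalgebra.

\subsection{The fundamental algebra}
Put $H=H(C)=H_0(\Omega C)$. For $c\in C_1$, let $[c]$ be the corresponding generator and put $\tau(c)=\eps(c)+[c]$. With the appropriate sign for $[c]$, the cobar differential says that $H$ is the ring generated by a linear map $\tau:C_1\to H$ subject to
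\begin{equation}\label{rel}
\tau(s_01)=1,\qquad\tau\circ(1||1)=\mu\circ(\tau\otimes\tau)\circ(1|12|2).
\end{equation}
Here $\mu$ is the multiplication, and the second relation is an identity of maps $C_2\to H$. The augmentation $\eps:H\to\ZZ$ satisfies $\eps\tau=\eps$. If $C=\ZZ[X]$ for a reduced Kan complex $X$, then $H=\ZZ[\pi_1X]$ and $\tau$ sends an edge to its homotopy class.

\subsection{Links}
A \emph{link} in a string is a distinguished letter which occurs exactly twice. We always apply $\tau$ to the tensor factor $C_1$ of a link, and call the result its \emph{value}. A string with $k$ ordinary letters and $r$ links thus defines a map
$$C_n\to C_{n_1}\otimes\cdots\otimes C_{n_k}\otimes H^{\otimes r}.$$
Applying $\eps$ to the value of a link deletes the link.

\begin{lem}\label{rules}
The following rules hold in every string.
\begin{itemize}
\item[(a)] Suppose that a set of links fills a substring which contains no bar and no other letter. Then these links have value $1$ and may be deleted.
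\item[(b)] A link $a\cdots a$ may be split at any gap between its occurrences into two links $a'\cdots a'a''\cdots a''$. The value of $a$ is the product of the values of $a'$ and $a''$.
\item[(c)] Adjacent occurrences of two different links may be interchanged.
\end{itemize}
\end{lem}

\begin{proof}
(a) The string is obtained by substituting some $v\in\LL(1,\dots,1;0)$ for a letter which occurs once. Since $C$ is reduced, the factor of that letter is $C_0=\ZZ$, and $v(1)=s_01\otimes\cdots\otimes s_01$.

(b) Replace $a$ by a letter with three occurrences, the middle one in the chosen gap. Now substitute the second relation of (\ref{rel}) for this letter.

(c) We first show that a link $a$ which encloses a single occurrence of a link $b$, and nothing else, has value $1$ and may be deleted. Suppose that the string has the form $aba\cdots b$. Splitting $b$ gives $ab'ab'b''\cdots b''$. By (a) we may delete $a$ and $b'$, and what remains is the original string without $a$. The form $b\cdots aba$ is symmetric.

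Now a string $a\cdots ba$ splits as $a'\cdots a'a''ba''$, and deleting $a''$ gives $a\cdots ab$. Likewise $ab\cdots a$ splits as $a'ba'a''\cdots a''$, and deleting $a'$ gives $ba\cdots a$.
\end{proof}

Coproducts on cobar constructions go back to Baues \cite{Bau}. We need only the one on $H_0$, cf.\ \cite{RZ2}.

\begin{prp}\label{bialg}
The string $ab|ab$, with two links, defines a coproduct on $H(C)$ which makes it a cocommutative bialgebra, naturally in $C$.
\end{prp}

\begin{proof}
We check that the map $ab|ab:C_1\to H\otimes H$ satisfies (\ref{rel}). The first relation follows from rule (a). For the second, split both links of $ab||ab$ between the two bars and reorder by rule (c). This gives $ab|aba'b'|a'b'$, which is $1|12|2$ with a copy of $ab|ab$ substituted for each letter. Hence we obtain a ring map $H\to H\otimes H$. Coassociativity and cocommutativity follow from (c), and the counit axiom follows by deleting a link.
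\end{proof}

By substitution we obtain a fourth rule.
\begin{itemize}
\item[(d)] \emph{Applying the coproduct to the value of a link amounts to replacing this link by two parallel links.}
\end{itemize}

\subsection{The covering construction}
Call $C$ \emph{grouplike} if the bialgebra $H(C)$ is a group algebra $\ZZ[\pi]$. The group $\pi$ is then the set of group-like elements of $H(C)$, so it is functorial in $C$. The coalgebra $\ZZ[X]$ of a reduced Kan complex is grouplike, with $\pi=\pi_1X$. So is every coalgebra connected to it by cobar equivalences.

Let $C$ be grouplike, and put $\widetilde C_n=\ZZ[\pi]\otimes C_n$. Given $w\in\LL(n_1,\dots,n_k;n)$, form a string $w^+$ by inserting, for each letter $i$, a link $a_i$ which starts at the left end of $w$ and ends just before the first occurrence of $i$. By (c), the order of the starting points is immaterial. Write
$$w^+(c)=\sum c_1\otimes\cdots\otimes c_k\otimes h_1\otimes\cdots\otimes h_k,\qquad h_i\in\pi,$$
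and define, for $g\in\pi$,
$$\widetilde w(g\otimes c)=\sum(gh_1\otimes c_1)\otimes\cdots\otimes(gh_k\otimes c_k).$$

\begin{prp}\label{univ}
These operations make $\widetilde C$ a flat $\LL$-coalgebra, natural in $C$, on which $\pi$ acts by left multiplication. If $X$ is a reduced Kan complex with universal cover $\widetilde X$, then $\widetilde{\ZZ[X]}=\ZZ[\widetilde X]$.
\end{prp}

\begin{proof}
The unit axiom follows from (a). Compatibility with permutations and with the $\pi$-action is clear.

Let $v$ be a string with $l$ letters, and consider $\widetilde w$ followed by $\widetilde v$ on the $i$-th factor. This composite is computed by the string $w^+\circ_iv^+$. Let $b_1,\dots,b_l$ be the links of $v^+$. The group element attached to the $t$-th letter of $v$ is $g$, times the value of $a_i$, times the value of $b_t$. Thus the value of $a_i$ is used $l$ times. By (d) we may replace $a_i$ by $l$ parallel links $a_{i1},\dots,a_{il}$; if $l=0$, we delete it.

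The link $a_{it}$ ends where the first segment of $v^+$ has been inserted, and $b_t$ starts there. The two are separated only by occurrences of other links. By (c) we can make them adjacent, and by (b) we can merge them. The merged link runs from the left end of the string to the first occurrence of the $t$-th letter of $v$. The resulting string is $(w\circ_iv)^+$, which proves associativity.

For $C=\ZZ[X]$ and a simplex $c$, the element $h_i$ is the class of the edge of $c$ from its initial vertex to the initial vertex of $c_i$. This is the standard description of $\widetilde X$, with $\widetilde X_n=\pi\times X_n$.
\end{proof}

\begin{lem}\label{qiso}
A cobar equivalence $C\to D$ of grouplike coalgebras induces an isomorphism of fundamental groups and an equivariant equivalence $|\widetilde C|\to|\widetilde D|$.
\end{lem}

\begin{proof}
The strings of the degeneracies and of the faces $d_i$, $i>0$, begin with a letter. By (a), these operators act on $\widetilde C$ through $C$. The face $d_0$ is the string $w=|1|\cdots|1$, so that $w^+=a|a1|1|\cdots|1$. Hence
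$$d_0(h\otimes c)=h\otimes d_0c+\sum h[c']\otimes c'',$$
where $\sum c'\otimes c''$ is the $(1,n-1)$-component of the coproduct of $c$. Thus $N\widetilde C$ is the twisted tensor product of $H(C)$ and $NC$.

The twisted tensor product of $\Omega C$ and $NC$ is a resolution of the $\Omega C$-module $\ZZ$. It is filtered with quotients $\Omega C\otimes N_jC$, and the groups $N_jC$ are flat. Therefore $N\widetilde C$ computes $H(C)\otimes^{\mathbb L}_{\Omega C}\ZZ$, which is invariant under cobar equivalences.
\end{proof}

\section{Group-like points of integral chains}\label{points}

\subsection{Points with coefficients}
Let $\DD$ be the derived $\infty$-category of bounded below complexes of abelian groups. Put $\PP=\mathrm{Ind}(\DD^\op)$, formed in a larger universe. (Pro-objects are used for a similar purpose in \cite{BaB}.) The $\infty$-category $\PP$ is stable, $\ZZ$-linear and presentably symmetric monoidal. Its objects are the exact functors from $\DD$ to spectra, and limits and colimits are computed pointwise. A complex $V$ defines an object $V^\flat$, and we have
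$$\map(V^\flat,\Phi)=\Phi(V),\qquad(V\otimes W)^\flat=V^\flat\otimes W^\flat.$$
A coalgebra $C$ in $\DD$ thus gives a commutative algebra $C^\flat$. For a commutative algebra $\Phi$ in $\PP$ and a space $Y$, put
$$R_\Phi(C)=\Map_{\CAlg(\PP)}(C^\flat,\Phi),\qquad R_\Phi(Y)=R_\Phi(\ZZ[Y]).$$
This construction preserves limits in $\Phi$. Since $R_\Phi(*)\simeq*$, there is a map $\eta:Y\to R_\Phi(Y)$, natural in $Y$ and in $\Phi$.

A connective $E_\infty$-algebra $T$ over $\ZZ$ defines a commutative algebra $V\mapsto T\otimes V$ in $\PP$, which we again denote by $T$. It is the image of the unit under the right adjoint of the base change functor $\PP\to\mathrm{Ind}(\Mod_T^\op)$. By adjunction, $R_T(C)$ is the space of maps $T\to T\otimes C$ of coalgebras in $\Mod_T$. Consequently, a map $X\to R_T(Y)$ is the same as a coalgebra map $T[X]\to T[Y]$. For $g:X\to Y$, the map $\eta g$ corresponds to $T[g]$. We write $R$ for $R_\ZZ$.

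We also need the following two algebras in $\PP$:
$$\Lambda=\prod_p\lim_r\ZZ/p^r,\qquad\Lambda_\QQ=\Lambda\otimes\QQ.$$
Thus $\Lambda(V)=V^\wedge$ is the product of the derived $p$-completions of $V$, and $\Lambda_\QQ(V)=V^\wedge\otimes\QQ$. All these algebras send connective complexes to connective spectra. \emph{We assume this of $\Phi$ from now on.}

\begin{lem}\label{formal}
\emph{(a)} Let $u:B\to B'$ be a map of commutative algebras in $\PP$ such that $\map(u\otimes W^\flat,\Phi)$ is an equivalence for all $W\in\DD$. Then $u$ induces an equivalence of the spaces of algebra maps to $\Phi$.

\emph{(b)} The functor $R_\Phi$ preserves fibre sequences $Y\to Y'\to K$ in which $K$ is simply connected.

\emph{(c)} If $Y\to\{Y_j\}$ is a map to a tower, and the connectivity of $Y\to Y_j$ tends to infinity, then $R_\Phi(Y)\simeq\lim R_\Phi(Y_j)$.
\end{lem}

\begin{proof}
(a) The maps of $\PP$ with the stated property are closed under colimits. They are closed under tensoring with arbitrary objects, since the $W^\flat$ generate $\PP$. They are therefore preserved by the free algebra functor $\Sym$. Now use the monadic resolution, which gives $\Map_{\CAlg(\PP)}(B,\Phi)\simeq\Tot\,\Map_\PP(\Sym^{\circ\bullet}B,\Phi)$.

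(b) The fibre of $R_\Phi(Y')\to R_\Phi(K)$ is the space of algebra maps to $\Phi$ from the pushout of $\ZZ^\flat\leftarrow\ZZ[K]^\flat\to\ZZ[Y']^\flat$. This pushout is the realization of the simplicial object $\ZZ[Y'\times K^\bullet]^\flat$. By (a), it suffices to show that
$$\Phi(\ZZ[Y]\otimes W)\to\Tot\,\Phi(\ZZ[Y'\times K^\bullet]\otimes W)$$
is an equivalence. By the Eilenberg--Moore theorem \cite{EM}, $\ZZ[Y]$ is the totalization of $\ZZ[Y'\times K^\bullet]$. The $s$-th layer of the $\Tot$-tower is $s$-connective, because $K$ is simply connected. So the connectivity of $\ZZ[Y]\to\Tot_s$ tends to infinity. The functor $\Phi(-\otimes W)$ commutes with the finite limit $\Tot_s$, and it lowers connectivity by at most a constant. The claim follows.

(c) By the same connectivity argument, $\Phi(\ZZ[Y]\otimes W)\simeq\lim\Phi(\ZZ[Y_j]\otimes W)$. Apply (a).
\end{proof}

\begin{lem}\label{EMspace}
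Let $\Phi$ be $\QQ$ or $\Lambda_\QQ$, let $A$ be any abelian group, and let $K=K(A,n)$ with $n\geq1$. The canonical map $\lambda:\ZZ[K]\to A[n]$ induces an equivalence $R_\Phi(K)\simeq\Omega^\infty\Phi(A[n])$.
\end{lem}

\begin{proof}
Choose a reduced simplicial set $M$ whose reduced chains $U=\widetilde\ZZ[M]$ represent $A[n]$. By the Dold--Thom theorem we may take for $K$ the infinite symmetric product of $M$. Then $\ZZ[K]$ is levelwise the polynomial ring on the elements $u_x=x-1$, for $x$ a simplex of $M$ other than the base point. Thus $\ZZ[K]=\bigoplus_sS^sU$, where $S^s$ is the levelwise symmetric power, and $\lambda$ is the projection to $S^1U$. Both $S^sU$ and $U^{\otimes s}$ are $s$-connective \cite{DP}.

We apply Lemma \ref{formal}(a) to the map $\Sym(U^\flat)\to\ZZ[K]^\flat$ induced by $\lambda$. We must show that
\begin{equation}\label{triang}
\Phi\Big(\bigoplus_sS^sU\otimes W\Big)\longrightarrow\prod_r\Phi(U^{\otimes r}\otimes W)^{h\Sigma_r}
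\end{equation}
is an equivalence. The homotopy groups involved are rational, so homotopy fixed points compute invariants. In each degree only finitely many $r$ and $s$ contribute.

The $r$-th component of (\ref{triang}) is induced by $\lambda^{\otimes r}$ composed with the iterated diagonal. This map sends a simplex $m$ of $K$ to $\lambda(m)^{\otimes r}$. Its value on $u_{x_1}\cdots u_{x_s}=\prod(x_i-1)$ is an $s$-fold finite difference of a polynomial of degree $r$. It therefore vanishes on $S^sU$ for $s>r$, and on $S^rU$ it is the symmetrization map $\nu:S^rU\to U^{\otimes r}$. If $q:U^{\otimes r}\to S^rU$ is the projection, then $q\nu=r!$ and $\nu q=\sum_{\sigma\in\Sigma_r}\sigma$. On homotopy groups, (\ref{triang}) is therefore a finite triangular matrix with invertible diagonal entries.
\end{proof}

\subsection{Completions}
Let $Y$ be a connected nilpotent space, let $Y_p$ be its $p$-completion, and put $\widehat Y=\prod_pY_p$. We use the following standard facts, none of which requires finite type \cite{BK,MP}. The spaces $Y_p$ and $\widehat Y$ are connected and nilpotent. The map $Y\to\widehat Y$ is the localization with respect to mod $p$ homology for all $p$, and $Y\to Y_p$ is the localization for the single prime $p$. Completion preserves Postnikov limits, and it preserves fibre sequences of connected nilpotent spaces with simply connected base. The completion of $K(A,n)$ is $\Omega^\infty(A[n]^\wedge)$. We call $Y$ \emph{complete} if $Y\simeq\widehat Y$.

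The cofibre of $\ZZ[Y]\to\ZZ[\widehat Y]$ is rational. By Lemma \ref{formal}(a), we have $R_\Phi(Y)\simeq R_\Phi(\widehat Y)$ for $\Phi=\Lambda$, $\Lambda_\QQ$ and $\Fb_p$. Likewise $R_k(Y)\simeq R_k(Y_p)$ for $k=\FF_p$ and $\Fb_p$.

\begin{prp}\label{square}
For a connected nilpotent space $Y$, the natural square
$$\begin{array}{ccc}
Y&\overset{\eta}{\longrightarrow}&R_\QQ(Y)\\
\downarrow&&\downarrow\\
\widehat Y&\overset{\eta}{\longrightarrow}&R_{\Lambda_\QQ}(\widehat Y)
\end{array}$$
is cartesian.
\end{prp}

\begin{proof}
Let first $Y=K(A,n)$, and put $V=A[n]$. The canonical maps $\ZZ[Y]\to V$ and $\ZZ[\widehat Y]\to V^\wedge$ are compatible. They induce a map from our square to the image under $\Omega^\infty$ of the cartesian square with corners $V$, $V\otimes\QQ$, $V^\wedge$ and $V^\wedge\otimes\QQ$. This map is the identity on the left column. On the right column it is an equivalence, by Lemma \ref{EMspace} and because $R_{\Lambda_\QQ}(Y)\simeq R_{\Lambda_\QQ}(\widehat Y)$.

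A general $Y$ is the limit of a refined Postnikov tower, whose stages are principal fibrations classified by maps to spaces $K(A,n)$ with $n\geq2$. All four corners preserve these fibre sequences and this limit, by Lemma \ref{formal}(b),(c).
\end{proof}

\subsection{Two theorems in characteristic $p$}\label{input}
We use the following results.

\emph{Bachmann--Burklund} \cite[Theorem 1.2]{BaB}: chains with coefficients in $\Fb_p$ define a fully faithful functor from $p$-complete nilpotent spaces to coalgebras in $\Mod_{\Fb_p}$. Taking the point as source, we find that $\eta:Y_p\to R_{\Fb_p}(Y_p)$ is an equivalence.

\emph{Riedel} \cite{Ri}: for every connected space $Y$, the coalgebra $\FF_p[Y]$ is formally \'etale. This means that base change to a trivial square-zero extension $\FF_p\oplus M$, with $M$ connective, does not alter the space of maps from a connective coalgebra to $\FF_p[Y]$. In particular $R_{\FF_p}(Y)\to R_{\FF_p\oplus\FF_p[1]}(Y)$ is an equivalence.

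\begin{prp}\label{loops}
For complete connected nilpotent $Y$, there is a natural equivalence $R_\Lambda(Y)\simeq Y^{S^1}$. Under it, the map $R_\Lambda(Y)\to R_{\Fb_p}(Y)$ becomes evaluation at the base point of $S^1$, followed by $\eta$.
\end{prp}

\begin{proof}
The ring $\ZZ/p^{r+1}$ is a homotopy pullback of $\ZZ/p^r\to\FF_p\oplus\FF_p[1]\leftarrow\FF_p$. Riedel's theorem therefore shows that $R_{\ZZ/p^{r+1}}(Y)\to R_{\ZZ/p^r}(Y)$ is an equivalence. Hence $R_\Lambda(Y)\simeq\prod_pR_{\FF_p}(Y_p)$.

Let $\ZZ$ act on $\Fb_p$ by the Frobenius $\varphi$. The map $\varphi-1$ is surjective with kernel $\FF_p$, so $\FF_p\simeq\Fb_p^{\,h\ZZ}$ in $\CAlg(\PP)$. Thus $R_{\FF_p}(Y_p)\simeq R_{\Fb_p}(Y_p)^{h\ZZ}$. Since $\eta$ is natural in the coefficients, the equivalence $\eta:Y_p\to R_{\Fb_p}(Y_p)$ is equivariant for the trivial action on $Y_p$. We obtain $R_{\FF_p}(Y_p)\simeq Y_p^{S^1}$, and the map to $R_{\Fb_p}(Y_p)$ is as stated.
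\end{proof}

\begin{thm}\label{retraction}
On the $\infty$-category of spaces with nilpotent components, there is a natural transformation $\rho:R(Y)\to Y$ such that $\rho\eta\simeq\mathrm{id}$. For $T=\QQ$ and $T=\Fb_p$, the composite $\eta\rho:R(Y)\to R_T(Y)$ is homotopic to the change of coefficients.
\end{thm}

\begin{proof}
On complete connected nilpotent spaces, the free loop functor is corepresented by the completed circle $\widehat{S^1}$. By the Yoneda lemma, the space of natural transformations $Y^{S^1}\to R_{\Lambda_\QQ}(Y)$ is
$$R_{\Lambda_\QQ}(\widehat{S^1})\simeq R_{\Lambda_\QQ}(S^1)\simeq K(\ZZ^\wedge\otimes\QQ,1),$$
where we have used Lemma \ref{EMspace}. This space is connected. We may therefore fix a natural homotopy between the two composites
$$Y^{S^1}\simeq R_\Lambda(Y)\to R_{\Lambda_\QQ}(Y)\qquad\text{and}\qquad Y^{S^1}\overset{\mathrm{ev}}{\longrightarrow}Y\overset{\eta}{\longrightarrow}R_{\Lambda_\QQ}(Y).$$
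For connected nilpotent $Y$, this homotopy and Proposition \ref{square} give a natural map
$$\rho:R(Y)\longrightarrow R_\QQ(Y)\times_{R_{\Lambda_\QQ}(\widehat Y)}R_\Lambda(\widehat Y)\longrightarrow R_\QQ(Y)\times_{R_{\Lambda_\QQ}(\widehat Y)}\widehat Y\simeq Y.$$
The assertion about $T=\QQ$ holds by construction. The assertion about $T=\Fb_p$ follows from Proposition \ref{loops}.

Now let $Y$ have components $Y_i$. A point of $R(Y)$ gives a group-like element of $H_0(Y)=\ZZ[\pi_0Y]$, that is, an index $i$. The algebra $\ZZ[Y]^\flat$ is the product of $\ZZ[Y_i]^\flat$ and $\ZZ[Y\smallsetminus Y_i]^\flat$. The algebra maps which send the idempotent $(1,0)$ to $1$ are the maps out of the first factor. Hence $R(Y)\simeq\coprod_iR(Y_i)$. Thus both $R$ and the identity functor are left Kan extended from connected nilpotent spaces, and $\rho$ extends.

Finally, $\rho\eta$ is an endomorphism of the functor $Y\mapsto Y$, which is corepresented by the point. By the Yoneda lemma, it is homotopic to the identity.
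\end{proof}

\begin{cor}\label{diagrams}
Let $X,Y$ be diagrams of spaces with nilpotent components, indexed by a small $\infty$-category. The map
$$\Map(X,Y)\longrightarrow\Map(\ZZ[X],\ZZ[Y])$$
from maps of diagrams of spaces to maps of diagrams of coalgebras has a retraction. This retraction takes equivalences to equivalences.
\end{cor}

\begin{proof}
Send $f:\ZZ[X]\to\ZZ[Y]$ to $g=\rho\circ R(f)\circ\eta$. This is a map of diagrams, because $\eta$ and $\rho$ are natural transformations. If $f=\ZZ[u]$, then $g\simeq\rho\eta u\simeq u$.

At each object of the indexing category, Theorem \ref{retraction} gives $T[g]\simeq T\otimes f$ for $T=\QQ$ and for all $T=\Fb_p$. If $f$ is an equivalence, then $g$ is an isomorphism on homology with these coefficients, and hence on integral homology. A homology isomorphism between spaces with nilpotent components is an equivalence \cite{Dr}.
\end{proof}

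\section{Complete invariants of connected spaces}\label{invariants}

\begin{thm}\label{main}
Let $X$ and $Y$ be reduced Kan complexes.

\emph{(a)} They are homotopy equivalent if and only if $\ZZ[X]$ and $\ZZ[Y]$ are connected by a zigzag of cobar equivalences of flat reduced $\LL$-coalgebras.

\emph{(b)} Two maps $u,v:X\to Y$ are pointed homotopic if $\ZZ[u]$ and $\ZZ[v]$ become equal when the cobar equivalences are inverted in the category of grouplike $\LL$-coalgebras.
\end{thm}

\begin{proof}
(a) Necessity was noted in (\ref{cobar}). Conversely, suppose that such a zigzag is given. By Proposition \ref{bialg}, all its terms are grouplike, and it identifies their fundamental groups with one group $\pi$. Pass to universal covers and realize. By Propositions \ref{realization} and \ref{univ} and Lemma \ref{qiso}, we obtain an equivalence $\ZZ[\widetilde X]\simeq\ZZ[\widetilde Y]$ of $B\pi$-diagrams of coalgebras. The spaces $\widetilde X$ and $\widetilde Y$ are simply connected, so Corollary \ref{diagrams} gives an equivalence $\widetilde X\simeq\widetilde Y$ of $B\pi$-diagrams of spaces. Taking homotopy orbits, we get $X\simeq Y$.

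(b) Consider the category of pairs consisting of a group and a coalgebra with an action of this group. A morphism is a homomorphism together with a homotopy class of equivariant maps. The functor $C\mapsto(\pi,|\widetilde C|)$ to this category inverts cobar equivalences. So $u$ and $v$ induce the same homomorphism of fundamental groups, and their pointed lifts $\widetilde u,\widetilde v:\widetilde X\to\widetilde Y$ induce equivariantly homotopic maps of coalgebras. By Corollary \ref{diagrams}, $\widetilde u$ and $\widetilde v$ are equivariantly homotopic. The track of the base point is a loop in $\widetilde Y$, hence is null-homotopic. Therefore $u$ and $v$ are pointed homotopic.
\end{proof}

The next statement is the conjecture of \cite{RWZ} on simplicial coalgebras, where the modules are required to be projective.

\begin{cor}
Let $X,Y$ be reduced Kan complexes. Suppose that $\ZZ[X]$ and $\ZZ[Y]$ are connected by a zigzag of cobar equivalences of simplicial cocommutative coalgebras, each of which is levelwise torsion-free and equal to $\ZZ$ in degree $0$. Then $X$ and $Y$ are homotopy equivalent.
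\end{cor}

\begin{proof}
By (\ref{Lcoalg}), such a coalgebra is a flat reduced $\LL$-coalgebra, with the same cobar construction.
\end{proof}

There is also a version which refers to no point-set model. For a pointed connected space $X$, the chains $\ZZ[\Omega X]$ form a \emph{Hopf algebra}, that is, a group object in the $\infty$-category of coalgebras in $\DD$.

\begin{thm}
Pointed connected spaces $X$ and $Y$ are weakly equivalent if and only if the Hopf algebras $\ZZ[\Omega X]$ and $\ZZ[\Omega Y]$ are equivalent.
\end{thm}

\begin{proof}
An equivalence of Hopf algebras is an equivalence between the simplicial coalgebras $\ZZ[(\Omega X)^\bullet]$ and $\ZZ[(\Omega Y)^\bullet]$ given by the bar constructions. The components of a loop space are nilpotent. By Corollary \ref{diagrams}, the simplicial spaces $(\Omega X)^\bullet$ and $(\Omega Y)^\bullet$ are equivalent. Their realizations are $X$ and $Y$. The converse is clear.
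\end{proof}

\subsection{Cofibrant operads}\label{cofibrant}
We now show that $\LL$ cannot be replaced by an arbitrary model of the $E_\infty$-operad. From here on, operads have no nullary operations and dg coalgebras have no counit. Let $\XX$ be the surjection operad \cite{BF,MS}, and let $\Ass\to\XX$ be given by the cup product. Factor this map as
$$\Ass\longrightarrow\EE\longrightarrow\XX,$$
where the first map attaches free cells and the second is a surjective quasi-isomorphism in each arity. Then $\EE$ is an $E_\infty$-operad, cofibrant under $\Ass$.

A \emph{connected $\EE$-coalgebra} is a complex of free abelian groups in positive degrees with a coaction of $\EE$. The reduced normalized chains $\overline NX$ of a reduced simplicial set are an example. Cobar equivalences are defined by means of the underlying associative coalgebra.

\begin{lem}\label{acyclic}
Let $C,D$ be acyclic connected $\EE$-coalgebras whose cobar constructions are weakly equivalent as augmented dg algebras. Then there are cobar equivalences of connected $\EE$-coalgebras $C\to M\leftarrow D$.
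\end{lem}

\begin{proof}
The algebras $\Omega C$ and $\Omega D$ are cofibrant, so there is a quasi-isomorphism $\Omega C\to\Omega D$. Factor $\Omega C\amalg\Omega D\to\Omega D$ as an attachment of free generators of non-negative degree, followed by a quasi-isomorphism $A\to\Omega D$. Let $M$ be the reduced bar construction of $A$. The adjoint maps $C\to M\leftarrow D$ are cobar equivalences of associative coalgebras, because $\Omega M\to A$ is a quasi-isomorphism. They are also quasi-isomorphisms, so $M$ is contractible. Projection to the words of length one shows that $U=C\oplus D$ is a direct summand of the graded group $M$.

Let $P(r)\subset\Hom(M,M^{\otimes r})$ consist of the maps which send $U$ into $U^{\otimes r}$. These complexes form an operad $P$. The restriction $P(r)\to\Hom(U,U^{\otimes r})$ is surjective, with acyclic kernel $\Hom(M/U,M^{\otimes r})$. The coproduct of $M$ is a map $\Ass\to P$, and it is compatible with the $\EE$-coaction on $U$. Since $\Ass\to\EE$ attaches free cells, the coaction on $U$ lifts to a map $\EE\to P$ under $\Ass$. This is the required structure on $M$.
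\end{proof}

\begin{thm}\label{counter}
There are reduced Kan complexes $X$ and $Y$ which are not homotopy equivalent, although $\overline NX$ and $\overline NY$ are connected by cobar equivalences of connected $\EE$-coalgebras.
\end{thm}

\begin{proof}
Every group embeds in an acyclic group \cite{BDH}. Choose an acyclic group $\Gamma$ with an element $g$ of order $3$. Put $a=1+g-g^2\in\ZZ[\Gamma]$, an element of augmentation $1$. Let $\iota$ and $\kappa$ denote the inclusions of the spheres $S^3$ and $S^4$ in
$$Z=\big((B\Gamma\vee S^3)\cup_{a\iota}e^4\big)\vee S^4.$$
Let $\beta\in\pi_4Z$ be the composite of $\iota$ with the Hopf map $S^4\to S^3$. Define
$$X=Z\cup_{a\kappa}e^5,\qquad Y=Z\cup_{a\kappa+\beta}e^5.$$
Both spaces are acyclic, with fundamental group $\Gamma$.

The functor $\ZZ[\Omega(-)]$ from pointed connected spaces to augmented associative algebras preserves homotopy pushouts. The algebra $\ZZ[\Omega S^4]$ is free on one class of degree $3$. So the loop algebra of a space $Z\cup e^5$ depends only on the class in $H_3(\Omega Z)$ of the adjoint of the attaching map. The class of $\beta$ vanishes, since it comes from $H_3(\Omega S^3)=0$. Hence $\ZZ[\Omega X]\simeq\ZZ[\Omega Y]$ as augmented algebras. After replacing $X$ and $Y$ by reduced Kan complexes, (\ref{cobar}) and Lemma \ref{acyclic} give the cobar equivalences.

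It remains to distinguish $X$ from $Y$. The cover $\widetilde X$ is equivalent to the wedge of a complex with cells of dimensions $3,4$ and a complex with cells of dimensions $4,5$. So $Sq^2$ vanishes on $H^3(\widetilde X;\FF_2)$.

In $\widetilde Y$, the chain $(1+g)e^5$ is a cycle mod $2$, because $(1+g)a\equiv1+g^3\equiv0$. For $y\in H^3(\widetilde Y;\FF_2)$, the value of $Sq^2y$ on this cycle is $y((1+g)\iota)$, as one sees by collapsing the $4$-spheres. Now $H_3(\widetilde Y;\FF_2)=\FF_2[\Gamma]/\FF_2[\Gamma]a$. The class of $1+g$ in this quotient is non-zero. Indeed, $\FF_2[\Gamma]$ is free over $\FF_2[\langle g\rangle]$, and in the latter ring the only non-zero multiple of $a$ is $1+g+g^2$. Thus $Sq^2$ is non-zero on $H^3(\widetilde Y;\FF_2)$, and $X\not\simeq Y$.
\end{proof}

\begin{rmk}\label{between}
The normalized chains of an $\LL$-coalgebra carry a coaction of $\XX$, cf.\ \cite[3.10(c)]{BB}, and hence one of $\EE$. What a general $\EE$-coalgebra lacks is a finite formula for the diagonal of its cobar construction. For lattice paths, the single string $ab|ab$ of Proposition \ref{bialg} provides this formula in degree $0$. General $\XX$-coalgebras lie between the settings of Theorems \ref{main} and \ref{counter}, and neither theorem applies to them.
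\end{rmk}

\begin{thebibliography}{99}

\bibitem{BaB} T. Bachmann and R. Burklund, \emph{$\mathbb E_\infty$-coalgebras and $p$-adic homotopy theory}, arXiv:2402.15850.

\bibitem{BB} M. A. Batanin and C. Berger, \emph{The lattice path operad and Hochschild cochains}, Contemp. Math. \textbf{504} (2009), 23--52.

\bibitem{Bau} H.-J. Baues, \emph{The cobar construction as a Hopf algebra}, Invent. Math. \textbf{132} (1998), 467--489.

\bibitem{BDH} G. Baumslag, E. Dyer and A. Heller, \emph{The topology of discrete groups}, J. Pure Appl. Algebra \textbf{16} (1980), 1--47.

\bibitem{BF} C. Berger and B. Fresse, \emph{Combinatorial operad actions on cochains}, Math. Proc. Cambridge Philos. Soc. \textbf{137} (2004), 135--174.

\bibitem{BK} A. K. Bousfield and D. M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. \textbf{304}, Springer, 1972.

\bibitem{DP} A. Dold and D. Puppe, \emph{Homologie nicht-additiver Funktoren. Anwendungen}, Ann. Inst. Fourier \textbf{11} (1961), 201--312.

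\bibitem{Dr} E. Dror, \emph{A generalization of the Whitehead theorem}, Lecture Notes in Math. \textbf{249}, Springer, 1971, 13--22.

\bibitem{EM} S. Eilenberg and J. C. Moore, \emph{Homology and fibrations I}, Comment. Math. Helv. \textbf{40} (1966), 199--236.

\bibitem{Gl} S. Glasman, \emph{Day convolution for $\infty$-categories}, Math. Res. Lett. \textbf{23} (2016), 1369--1385.

\bibitem{Ho} G. Horel, \emph{Binomial rings and homotopy theory}, J. Reine Angew. Math. (2024).

\bibitem{HA} J. Lurie, \emph{Higher Algebra}, 2017.

\bibitem{Ma1} M. A. Mandell, \emph{$E_\infty$ algebras and $p$-adic homotopy theory}, Topology \textbf{40} (2001), 43--94.

\bibitem{Ma2} M. A. Mandell, \emph{Cochains and homotopy type}, Publ. Math. IH\'ES \textbf{103} (2006), 213--246.

\bibitem{MP} J. P. May and K. Ponto, \emph{More concise algebraic topology}, University of Chicago Press, 2012.

\bibitem{MS} J. E. McClure and J. H. Smith, \emph{Multivariable cochain operations and little $n$-cubes}, J. Amer. Math. Soc. \textbf{16} (2003), 681--704.

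\bibitem{RR} G. Raptis and M. Rivera, \emph{The simplicial coalgebra of chains under three different notions of weak equivalence}, Int. Math. Res. Not. (2024).

\bibitem{Ri} F. Riedel, \emph{On the deformation theory of $\mathbb E_\infty$-coalgebras}, arXiv:2303.12958.

\bibitem{RWZ} M. Rivera, F. Wierstra and M. Zeinalian, \emph{The simplicial coalgebra of chains determines homotopy types rationally and one prime at a time}, Trans. Amer. Math. Soc. \textbf{375} (2022); arXiv:2006.05362.

\bibitem{RZ1} M. Rivera and M. Zeinalian, \emph{Cubical rigidification, the cobar construction and the based loop space}, Algebr. Geom. Topol. \textbf{18} (2018), 3789--3820.

\bibitem{RZ2} M. Rivera and M. Zeinalian, \emph{Singular chains and the fundamental group}, Fund. Math. \textbf{253} (2021), 297--316.

\bibitem{St} M. Stelzer, \emph{Pointed integral coalgebras and $R$-local homotopy theory}, arXiv:2604.00713.

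\bibitem{Yu} A. Yuan, \emph{Integral models for spaces via the higher Frobenius}, J. Amer. Math. Soc. \textbf{36} (2023), 107--175.

\end{thebibliography}

\end{document}
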